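# Mixing by Orthogonal Analytic Shears

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alternating horizontal and vertical shears are a standard model of laminar stirring. Periodic protocols of this kind have been proved to mix when the velocity profiles have corners. Smooth profiles have turning points instead, and these tend to create elliptic islands. We show that the islands can be avoided altogether. A sinusoidal shear with a small drift, alternated with one orthogonal shear whose profile is a trigonometric polynomial, can be Bernoulli on the whole torus. Pierrehumbert's sine flow, at any small amplitude, is Bernoulli for a dense set of periodic phase sequences. In both cases correlations decay like $n^{-2}$, up to a power of $\log n$. The proofs rest on a criterion for this rate which is stable under finitely many constraints, and on a way of encoding a long stirring protocol in a single pair of shears.

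## 1 Introduction

### 1.1 Background

Let $\mu$ be Lebesgue measure on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. For periodic profiles $\psi,\varphi$ define the shears
$$F_\psi(x,y)=(x+\psi(y),y),\qquad G_\varphi(x,y)=(x,y+\varphi(x)).$$
Running the two shear flows in turn gives a time-periodic incompressible flow with period map $H=G_\varphi\circ F_\psi$. The map is *mixing* if the correlations
$$C_n(g,h)=\int (g\circ H^n)\,h\,d\mu-\int g\,d\mu\int h\,d\mu$$
tend to zero for all $g,h\in L^2$. A single elliptic island rules this out.

Myers Hill, Sturman and Wilson (2021) proved the Bernoulli property and exponential mixing for open sets of tent-shaped profiles. Elgindi, Liss and Mattingly (2023) treated symmetric tents of large amplitude and obtained optimal enhanced dissipation. Both arguments need the corners. The slope of a tent changes sign without ever being small, and so a constant cone field is invariant. A smooth periodic profile has turning points, near which this cone condition fails.

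For smooth shears, proofs of mixing have relied on randomness. The benchmark is the sine flow of Pierrehumbert (1994), which composes the maps
$$P_{\theta,\zeta}=G_{A\sin(2\pi x+\theta)}\circ F_{A\sin(2\pi y+\zeta)}$$
with a fixed amplitude $A$ and changing phases. With independent random phases it mixes exponentially (Blumenthal, Coti Zelati and Gvalani, 2023; see also Cooperman, 2023).

Much less is known when the protocol repeats. Dolgopyat, Fayad and Okunev (2026) show, under an expansion hypothesis, that a long random word repeated periodically keeps its mixing properties for an exponentially long time. For the closely related standard map, positive metric entropy at large parameters has recently been proved (OpenAI, 2026; Slijepčević, 2026), but islands occur for a residual set of these parameters (Duarte, 1994). To our knowledge, no periodic protocol of smooth orthogonal shears has been shown to mix the whole torus.

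More is known when the flow need not consist of shears. Katok (1979) and Gerber and Katok (1982) obtained smooth Bernoulli maps of surfaces by slowing down hyperbolic maps near finitely many points. Gerber (1985) proved that such maps are conditionally stable and deduced analytic examples; see also Lewowicz and Lima de Sá (1991). Polynomial mixing rates for maps with neutral points were found by Liverani and Martens (2005), Pesin, Senti and Shahidi (2020) and Veconi (2025). In three dimensions there are smooth steady exponential mixers (Jiang and Zhang, 2026).

### 1.2 Statement of results

Write $\mathcal C_n(H)$ for the supremum of $|C_n(g,h)|$ over the unit ball of the Sobolev space $W^{1,2}(\mathbb T^2)$. This is the norm that governs the $H^{-1}$ decay of a passive scalar.

**Definition 1.** An area-preserving diffeomorphism $H$ has *property (P)* if it is Bernoulli, has non-zero Lyapunov exponents almost everywhere, and satisfies
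$$c\,n^{-2}\le \mathcal C_n(H)\le C\,n^{-2}(\log n)^{16}\qquad(n\ge2)$$
for some $c,C>0$.

Our main result is that two smooth shears are enough, and that the shape of one of them can be prescribed.

**Theorem 1.** *Let $\psi$ be smooth, with mean zero and least period one; for example $\psi(y)=\sin2\pi y$. For every sufficiently large integer $N$ there are a number $0<\varepsilon=O(N^{-2})$ and a real trigonometric polynomial $\varphi=O(N^{-1})$ such that*
$$H=G_\varphi\circ F_{1/N+\varepsilon\psi}$$
*has property (P). The property persists for all smooth profiles which are $C^2$-close to these and have the same values and first derivatives at a certain finite set of points.*

The second result concerns the sine flow itself.

**Theorem 2.** *There is $A_0>0$ such that the following holds for every amplitude $0<A<A_0$. Any finite sequence of phases can be extended to a finite sequence $(\theta_i,\zeta_i)_{1\le i\le m}$ for which $P_{\theta_m,\zeta_m}\circ\dots\circ P_{\theta_1,\zeta_1}$ has property (P).*

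Thus periodic protocols that mix for all time are dense in the space of all phase sequences.

**Corollary 1.** *For the time-periodic velocity fields of Theorems 1 and 2 and every $\epsilon>0$, mean-zero solutions of the advection–diffusion equation with diffusivity $\kappa$ decay in $L^2$ on the time scale $O(\kappa^{-1/2-\epsilon})$.*

The rate in property (P) is polynomial. We do not settle whether smooth shears can mix exponentially.

Section 2 states our mixing criterion. Section 3 builds a map satisfying it, and section 4 proves the criterion. Sections 5 and 6 prove Theorems 2 and 1, and section 7 discusses what remains open.

## 2 Proof outline

We describe cone fields by quadratic forms, following Lewowicz (1980). For a non-empty finite set $Z\subset\mathbb T^2$ put $d(x)=\operatorname{dist}(x,Z)$.

**Definition 2.** A smooth area-preserving diffeomorphism $f$ of $\mathbb T^2$ is *weakly hyperbolic* if there are such a set $Z$, a smooth field $Q$ of quadratic forms on $\mathbb T^2\setminus Z$, and a constant $C$ such that:

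- **(W1)** $f(p)=p$ and $Df(p)=I$ for every $p\in Z$;
- **(W2)** $|Q|\le C$, $\det Q\le-1/C$ and $|\nabla Q|\le C/d$;
- **(W3)** $Q_{f(x)}(Df\,v)-Q_x(v)\ge d(x)|v|^2/C$ for all $x\notin Z$ and all $v$.

These conditions are preserved by taking powers and by smooth area-preserving conjugacy.

**Theorem 3.** *If some power of a smooth area-preserving diffeomorphism $H$ of $\mathbb T^2$ is weakly hyperbolic, then $H$ has property (P).*

Besides the local theory of invariant manifolds, recalled in Lemma 4, the proof uses the following consequence of the work of Pesin (1977).

**Theorem 4 (Pesin).** *A mixing area-preserving $C^2$ diffeomorphism of a closed surface with non-zero Lyapunov exponents almost everywhere is Bernoulli.*

Given Theorem 3, the task is to find weakly hyperbolic maps made of shears. We construct one weakly hyperbolic Hamiltonian map and show that every nearby map satisfying (W1) is also weakly hyperbolic. Since (W1) consists of finitely many equations, it can be arranged by a degree argument in any class of maps rich enough to approximate Hamiltonian families.

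The difficulty is that neither class is obviously rich. The sine flow has a fixed amplitude and a fixed order of shears, so it has no evident inverses. A product of two shears depends on only two functions of one variable. We produce approximate inverses by a quadratically convergent iteration. For two shears, we use the coordinate $x$ both as a position on a fine scale and as a clock on a coarse scale.

## 3 Establishing non-uniform hyperbolicity

The construction below is a slow-down in the sense of Katok (1979) and Gerber and Katok (1982), chosen so that the cone condition can be checked by hand.

**Proposition 1.** *There is a weakly hyperbolic Hamiltonian diffeomorphism $f$ of $\mathbb T^2$ for which $Z$ has six points.*

*Proof.* The quotient $\mathbb T^2/\pm$ is a flat sphere with four cone points of angle $\pi$. The matrix $\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$ induces a map of this sphere which fixes each cone point.

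Take the cyclic triple cover branched over three of the cone points, with the same monodromy at each. By the Riemann–Hurwitz formula it is a torus. It has three cone points of angle $3\pi$ and three of angle $\pi$, which together form $Z$. The map preserves the monodromy, so it lifts and commutes with the deck transformation $\Delta$.

The quotient by $\Delta$ is a sphere, so the action on first homology satisfies $1+\Delta_*+\Delta_*^2=0$. The centraliser of such a matrix in $\mathrm{SL}_2(\mathbb Z)$ is finite. Hence some power $f_0$ of the lift is isotopic to the identity and fixes every cone point and every separatrix.

Let $(u,s)$ be flat coordinates along the unstable and stable directions. They are defined up to translation and a common sign, so $Q=du^2-ds^2$ is well defined away from $Z$. Near a cone point, $f_0$ is the time-one map of the Hamiltonian $\chi us$ for some $\chi>0$.

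Use flat polar coordinates $(r,\vartheta)$ there, and replace this Hamiltonian by $K=\sigma(r)\,us$. Choose $\sigma>0$ equal to $\chi$ outside a small disc and proportional to $r$ near $0$, with
$$a:=r\sigma'/\sigma\in[0,1],\qquad |ra'|\le\tfrac12 .$$
Use the same $\sigma$ at all six points, and call the resulting map $f_1$.

Along the linearised flow of $K$,
$$\frac{d}{dt}Q=2K_{us}(du^2+ds^2)+2(K_{uu}+K_{ss})\,du\,ds .$$
Direct differentiation gives
$$K_{us}=\sigma\Big[1+a+\tfrac14(a^2-2a+ra')\sin^22\vartheta\Big],\qquad K_{uu}+K_{ss}=\tfrac12\sigma\,(a^2+4a+ra')\sin2\vartheta .$$
Therefore
$$2K_{us}-|K_{uu}+K_{ss}|\ge\sigma\,(2-a-\tfrac12)\ge\sigma/2 .$$
This gives (W3) in the flat metric near $Z$. Elsewhere $f_1$ is affine and hyperbolic, and (W3) is clear.

At a cone point of angle $k\pi$ take $z=\sqrt{k/2}\,r\,e^{2i\vartheta/k}$ as a smooth coordinate. It preserves area. Near $z=0$, the function $K$ is a multiple of $|z|^2\operatorname{Im}z$ when $k=1$, and of $\operatorname{Im}z^3$ when $k=3$. So $f_1$ is smooth and satisfies (W1). The flat metric and $Q$ are homogeneous of degree zero in $z$, which gives (W2) and (W3) in the smooth structure. By Moser's theorem we may identify the surface with $(\mathbb T^2,\mu)$.

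Finally, $f_1$ commutes with $\Delta$. Its mean translation vector in $\mathbb R^2/\mathbb Z^2$ is therefore fixed by $\Delta_*$, and so is annihilated by $3$. Thus $f=f_1^3$ is isotopic to the identity with zero mean translation, which means that it is Hamiltonian. ∎

The next lemma is an elementary form of Gerber's conditional stability.

**Lemma 1.** *Let $f$ be weakly hyperbolic. Any smooth area-preserving $g$ which is sufficiently $C^2$-close to $f$ and satisfies (W1) on the same set $Z$ is weakly hyperbolic.*

*Proof.* Let $\epsilon$ be the $C^2$ distance between the maps. They have the same 1-jets on $Z$, so $|g-f|\le C\epsilon d^2$ and $|Dg-Df|\le C\epsilon d$. By (W2), $|g^*Q-f^*Q|\le C\epsilon d$. Hence (W3) holds for $g$, with the same $Q$, when $\epsilon$ is small. ∎

**Lemma 2 (Tuning Lemma).** *There are a smooth family of Hamiltonian diffeomorphisms $f_\lambda$, indexed by a closed ball $B\subset\mathbb R^{30}$, and a number $\eta>0$ with the following property. Every continuous family $(g_\lambda)_{\lambda\in B}$ of smooth area-preserving diffeomorphisms which is uniformly within $C^2$ distance $\eta$ of $(f_\lambda)$ contains a weakly hyperbolic map.*

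*Proof.* Take $f$ and $Z$ from Proposition 1. At each point of $Z$, cut off the five monomials of degrees one and two, to obtain functions $K_1,\dots,K_{30}$. Let $f_\lambda$ be $f$ composed with the time-one map of $\sum\lambda_iK_i$. Put
$$j(g)=(g(p),Dg(p))_{p\in Z}\in(\mathbb T^2\times \mathrm{SL}_2(\mathbb R))^6 .$$
The map $\lambda\mapsto j(f_\lambda)$ is a local diffeomorphism at $0$.

Take $B$ small, and then $\eta$ small. By Brouwer degree, $j(g_\lambda)=j(f)$ for some $\lambda\in B$. Lemma 1 applies to this $g_\lambda$. ∎

## 4 Rate of mixing

In this section we prove Theorem 3. The method is a quantitative version of Hopf's argument, and it needs no Markov structure. Fix a weakly hyperbolic $f$. The constants $c,C$ depend only on $f$, $Z$ and $Q$.

### 4.1 Regular points

By (W1) and Taylor's theorem,
$$|f^{\pm1}(x)-x|\le Cd(x)^2,\qquad \|Df^{\pm1}(x)\|\le1+Cd(x).\tag{1}$$
The natural time along an orbit is measured by
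$$S_n(x)=\sum_{i=0}^{n-1}d(f^ix),\qquad S_{-n}(x)=\sum_{i=1}^{n}d(f^{-i}x)\qquad(n\ge0).$$
By (1), $\log d$ changes by at most $Cd$ in one step. So $d$ changes by a bounded factor while $S$ grows by a bounded amount. In particular $S_{\pm n}(x)\to\infty$ for $x\notin Z$.

Cut the orbit of $x$ into blocks, on each of which the sum of $d$ lies in $[1,2]$. A block starting at $y$ has at most $C/d(y)$ steps. The corresponding iterate $\tilde f$ therefore satisfies
$$\|D\tilde f^{\pm1}\|\le C,\qquad \|D^2\tilde f\|\le C/d(y)$$
on the ball of radius $c\,d(y)$ about $y$ and its image. By (W3) it also satisfies $\tilde f^*Q-Q\ge c|\cdot|^2$ at $y$.

Hence each block multiplies $Q$ by at least $1+c$ on the cone $\{Q\ge0\}$, and similarly for $-Q$ in backward time. The blocks form a uniformly hyperbolic sequence. There are thus invariant directions $E^s,E^u$, with angle at least $c$, and a constant $\gamma>0$ such that
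$$\|Df^n|_{E^s(x)}\|\le Ce^{-2\gamma S_n(x)},\qquad \|Df^{-n}|_{E^u(x)}\|\le Ce^{-2\gamma S_{-n}(x)}\qquad(n\ge0).\tag{2}$$

For $0<r\le1$, call $x$ *$r$-regular* if
$$d(f^nx)\ge r\,e^{-\gamma S_n(x)/10}\quad\text{for all }n\in\mathbb Z .$$

**Lemma 3.** *The points which come within distance $t$ of $Z$ at some time $|i|\le n$ have measure at most $C(t^2+nt^3)$. The points which are not $r$-regular have measure at most $Cr^2$.*

*Proof.* Let $V_t=\{d<t\}$. By (1), $\mu(V_t\setminus f^{\pm1}V_t)\le Ct^3$. Splitting by the first time of entry to $V_t$ gives the first claim.

Suppose regularity fails at a time $n$ with $m\le S_n(x)<m+1$. Then the orbit has entered $V_t$, where $t=re^{-\gamma m/10}$. Each step before the first entry adds at least $t$ to $S$, so that entry occurs within $1+(m+1)/t$ steps. By the first claim, such points have measure at most $C(m+1)t^2$. Now sum over $m\ge0$. ∎

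Along an $r$-regular orbit, divide lengths at each block by $re^{-\gamma S_n/10}$. The block maps remain uniformly hyperbolic, and they now have uniformly bounded second derivatives on balls of a fixed size. The stable manifold and absolute continuity theorems for a Pesin block (Barreira and Pesin, 2007, Chapters 7 and 8) then apply with constants independent of $r$. In the original units they read as follows.

**Lemma 4.** *There is $\nu>0$ such that every $r$-regular point $x$ has local stable and unstable curves $W^s(x)$, $W^u(x)$, of length comparable to $r$, with these properties.*

*(a) For $z\in W^s(x)$ and $n\ge0$,*
$$|f^nz-f^nx|\le\min\{Ce^{-\gamma S_n(x)},\ d(f^nx)/2\},$$
*and likewise for $W^u(x)$ in backward time.*

*(b) Let $R$ be a measurable set of $r$-regular points with diameter at most $\delta\le cr$. For $x,y\in R$, the curves $W^s(x)$ and $W^u(y)$ meet in a single point $[x,y]$, within $C\delta$ of $R$. Within this distance, the tangent directions of the stable curves vary by at most $C(\delta/r)^\nu$, and so do those of the unstable curves.*

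*(c) Fix $x_0\in R$. Slide along stable curves to $W^u(x_0)$ and along unstable curves to $W^s(x_0)$, and use arc length on these two curves. This identifies $[R,R]$ with a product set. In these coordinates $\mu$ has a density between $1/C$ and $C$, which is constant up to a factor $1+O((\delta/r)^\nu)$.*

### 4.2 Two estimates

Fix a large time $n$ and an integer $p\ge10$ with $(p-1)\nu\ge3$. Set
$$L=\log n,\qquad J=\lceil C_0L^3\rceil,\qquad \rho=C_2L^4/n,\qquad n_0=\lceil C_1L/\rho\rceil .$$
The large constants $C_0$ and $C_1$ are specified below. We then take $C_2$ large enough that $n\ge3Jn_0$.

Divide the torus into squares of side about $\rho^p$. If a square contains a $\rho$-regular point, subdivide it by a grid of spacing $\rho^{2p}$ parallel to $E^s$ and $E^u$ at that point. Otherwise use any square grid of that spacing. Call the resulting partition $\mathcal P$, and let $\Pi$ denote averaging over its atoms. The atoms cut by the boundaries of the squares have total measure $O(\rho^p)$.

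We call $(\alpha,\beta)$ an *admissible pair* if
$$\alpha=a\circ f^{-m},\qquad \beta=b\circ f^{m'},\qquad n_0\le m,m'\le n,$$
where $a,b$ are constant on atoms and bounded by $1$. In what follows, "local curve" means a local stable or unstable curve of an $r$-regular point with $r\ge\rho$.

**Lemma 5.** *For each admissible pair there is a set $E$, with $\mu(E)\le CL^4\rho^2$, such that $\alpha$ is constant on every local unstable curve not contained in $E$, and $\beta$ is constant on every local stable curve not contained in $E$.*

*Proof.* Let $E$ consist of the points $z$ which come within $\rho$ of $Z$ at some time $|i|\le n$, together with those for which $f^{-m}z$ or $f^{m'}z$ is within $\rho^{2p+3}$ of the boundary of an atom. The boundaries have total length $O(\rho^{-2p})$. With Lemma 3, this gives the bound on $\mu(E)$.

Suppose $W^s(x)$ contains a point $z\notin E$. By Lemma 4(a), $d(f^ix)\ge\rho/2$ for $0\le i\le n$. Hence $S_{m'}(x)\ge C_1L/2$. For large $C_1$, the curve $f^{m'}W^s(x)$ then has diameter less than $\rho^{2p+3}$. It contains $f^{m'}z$, so it lies in a single atom. The argument for $\alpha$ is the same. ∎

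The first estimate says that $\alpha$ and $\beta$ are nearly independent inside atoms.

**Lemma 6.** *For every admissible pair,*
$$\Big|\int\alpha\beta\,d\mu-\int\Pi\alpha\,\Pi\beta\,d\mu\Big|\le CL^4\rho^2 .$$

*Proof.* The difference equals $\sum_{D\in\mathcal P}\mu(D)\operatorname{Cov}_D(\alpha,\beta)$. Let $R$ be the set of $\rho$-regular points in $D$. By Lemma 3, the cut atoms and the atoms with $\mu(R)<\mu(D)/2$ contribute $O(\rho^2)$ in total.

Consider any other atom. By Lemma 4(b), applied in the square containing $D$, the set $[R,R]$ lies in a parallelogram $D^+$ obtained by enlarging $D$ by a factor $1+O(\rho^2)$. It also contains $R$. By Lemma 4(c), normalised area on $D$ therefore differs from the normalised product measure on $[R,R]$ by at most
$$C\big(\rho^2+\mu(D\setminus R)/\mu(D)\big)$$
in total variation.

On $[R,R]$, replace $\alpha$ by its averages along unstable fibres, and $\beta$ by its averages along stable fibres. By Lemma 5 this changes them only on $E$. The new functions are independent for the product measure. Hence
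$$\mu(D)\,|\operatorname{Cov}_D(\alpha,\beta)|\le C\big(\rho^2\mu(D)+\mu(D\setminus R)+\mu(E\cap D^+)\big).$$
The sets $D^+$ have bounded overlap, so summing over $D$ proves the lemma. ∎

The second estimate says that $\alpha$ and $\beta$ can be close to each other only if they are nearly constant. Norms are taken in $L^2(\mu)$.

**Lemma 7 (Hopf inequality).** *For every admissible pair,*
$$\Big\|\alpha-\int\alpha\,d\mu\Big\|^2\le CL^2\big(\|\alpha-\beta\|^2+\mu(E)+\rho^2\big),$$
*where $C$ does not depend on $C_0$, $C_1$ or $C_2$.*

*Proof.* Put $e=|\alpha-\beta|+2\cdot\mathbf 1_E$. For $R$ as in Lemma 4(b), with $r\ge\rho$, Lemma 5 gives
$$|\beta(x)-\alpha(y)|\le e([x,y])\qquad(x,y\in R).$$
Square this, integrate over $R\times R$, and use Lemma 4(c). If $\mu(R)\ge c\delta^2$, we obtain
$$\int_R|\alpha-\alpha_R|^2\,d\mu\le C\int_{[R,R]}e^2\,d\mu,\tag{3}$$
where $\alpha_R$ is the mean of $\alpha$ on $R$.

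Next we extend (3) to most of an arbitrary dyadic square. Consider dyadic squares of side $\delta$, and put $r=\delta/c_1$. Here $c_1$ is a constant so small that Lemma 4(b) applies to the union of two adjacent squares. Call a square *bad* if more than a fraction $10^{-3}$ of it is not $r$-regular. By Lemma 3 there are at most $b_0$ bad squares of each size, where $b_0$ is a constant.

Fix a large power of two $M\ge10^3b_0$. Subdivide a dyadic square $I$ into $M\times M$ small squares. Let $I'$ be the set of $r$-regular points in those rows which contain no bad square. Then $\mu(I')\ge0.99\,\mu(I)$.

Some column also contains no bad square, and it connects all these rows. Apply (3) to each adjacent pair of small squares in these rows and this column. There are boundedly many such pairs, and consecutive pairs share a definite fraction of their regular points. Writing $c_I$ for the mean of $\alpha$ on $I'$, and $3I$ for the concentric square three times as large, we obtain
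$$\int_{I'}|\alpha-c_I|^2\,d\mu\le C\int_{3I}e^2\,d\mu .\tag{4}$$

This holds at all scales, from the unit square down to the finest scale at which $r\ge\rho$. There are $O(L)$ such scales. If $\hat I$ is the parent of $I$, then $\mu(I'\cap\hat I')\ge\mu(I)/2$. So (4) gives
$$\mu(I)\,|c_I-c_{\hat I}|^2\le C\int_{3\hat I}e^2\,d\mu .$$
Let $c_*$ be the constant attached to the unit square. Summing along the ancestors of each finest square and using the Cauchy–Schwarz inequality,
$$\sum_{I\text{ finest}}\mu(I)\,|c_I-c_*|^2\le CL^2\|e\|^2 .$$

At most $b_0$ of the finest squares contain a bad small square. In every other finest square, $I\setminus I'$ consists of irregular points. So the finest sets $I'$ cover all but $O(\rho^2)$ of the torus. Together with (4) and $|\alpha|\le1$, this yields
$$\|\alpha-c_*\|^2\le CL^2\|e\|^2+C\rho^2 ,$$
and the lemma follows. ∎

### 4.3 Proof of Theorem 3

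Let $Ug=g\circ f^{-1}$ and $\mathcal L=\Pi U^{n_0}\Pi$. Take a mean-zero function $a$, constant on atoms and bounded by $1$. Put $a_i=\mathcal L^ia$ and $v_i=\|a_i\|^2$.

Since $U$ is unitary and $\Pi$ is an orthogonal projection,
$$\|U^{n_0}a_i-a_{i+1}\|^2=v_i-v_{i+1},\qquad \|a_{i+1}-U^{-n_0}a_{i+2}\|^2=v_{i+1}-v_{i+2}.$$
Apply Lemma 7 to the admissible pair $\alpha=U^{n_0}a_i$, $\beta=U^{-n_0}a_{i+2}$. It gives
$$v_{i+2}\le v_i\le CL^2\big(v_i-v_{i+2}+\mu(E)+\rho^2\big).$$
So $v_i$ contracts by a factor $1-cL^{-2}$ every two steps, up to an additive error $O(L^4\rho^2)$. For large $C_0$ we conclude that
$$\|\mathcal L^Ja\|^2\le CL^6\rho^2 .$$
The same argument, with the roles of $a_i$ and $a_{i+2}$ exchanged, gives this bound for the adjoint $\mathcal L^*$.

Let $b$ be another function of the same kind. For $n_0\le m\le n$, Lemma 6 shows that $\langle U^{m+n_0}a,b\rangle$ differs by $O(L^4\rho^2)$ from each of
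$$\langle U^m\mathcal La,b\rangle\qquad\text{and}\qquad\langle U^ma,\mathcal L^*b\rangle .$$
Use each approximation $J$ times. This is allowed because $n\ge3Jn_0$. We obtain
$$|\langle U^na,b\rangle|\le\|\mathcal L^Ja\|\,\|\mathcal L^{*J}b\|+CJL^4\rho^2\le CL^7\rho^2\le Cn^{-2}L^{15}.$$

Now let $g$ be a mean-zero function in the unit ball of $W^{1,2}$. Truncating its Fourier series at frequency $n^2$ changes it by $O(n^{-2})$ in $L^2$. The truncation is bounded by $C\sqrt L$, and its gradient by $Cn^2$. Applying $\Pi$ therefore changes it by a further $O(n^{-2})$. Doing this for both observables gives
$$\mathcal C_n(f)\le Cn^{-2}(\log n)^{16}.$$

For the lower bound, take a bump function $g$ of height one and radius $c/n$, centred at a point of $Z$. Its $W^{1,2}$ norm is bounded. By (1), points of its support move by $O(c^2/n)$ in $n$ steps. For small $c$ this gives $C_n(g,g)\ge c'n^{-2}$.

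If $f=H^q$, both bounds pass to $H$ by composing one observable with a power $H^j$, $|j|<q$. In particular $H$ is mixing. By (2) and the ergodic theorem, the top Lyapunov exponent of $f$ is at least $2\gamma\int d\,d\mu>0$. Theorem 4 now gives the Bernoulli property. ∎

## 5 The sine flow

Let $\mathcal S$ be a class of maps which is closed under composition and described by control parameters, such as phases. Call a compact family of maps *approximable* if it is a uniform $C^2$ limit of families in $\mathcal S$ whose controls depend continuously on the parameter. Compositions and uniform $C^2$ limits of approximable families are approximable.

The next lemma is a variant of a theorem of Berger and Turaev (2022).

**Lemma 8.** *Let $\mathcal K$ be a set of positive integers with greatest common divisor one. Suppose that, for every $\theta$ and every $k\in\mathcal K$, the families*
$$G_{a\cos(2\pi x+\theta)},\qquad F_{a\cos(2\pi ky+\theta)}\qquad(|a|\le1)$$
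*are approximable. Then so is the family of time-one maps of any compact smooth family of time-dependent Hamiltonians.*

*Proof.* Consider the smooth functions whose Hamiltonian flows, for $|t|\le1$, form an approximable family. By the Lie–Trotter formulas for sums and brackets, they form a Lie algebra.

Write $e_m=e^{2\pi i\,m\cdot(x,y)}$. The complexified algebra contains $e_{(\pm1,0)}$ and $e_{(0,\pm k)}$ for $k\in\mathcal K$. The bracket $\{e_m,e_{m'}\}$ is a non-zero multiple of $e_{m+m'}$ whenever $m$ and $m'$ are not parallel. We therefore obtain, in turn:

- $e_{(\pm1,l)}$ for all $l$;
- $e_{(j,l)}$ for all $j$ and all $l\ne0$;
- $e_{(j,0)}$ for all $j\ne0$.

So the algebra contains all mean-zero trigonometric polynomials.

Given a family of Hamiltonians, truncate their Fourier series, freeze time on short intervals, and split each frozen Hamiltonian into its modes. This approximates the time-one maps by a fixed product of flows of single modes, run for times depending continuously on the parameter. ∎

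Now let $\mathcal S$ be the set of *words*, that is, finite compositions of the maps $P_{\theta,\zeta}$ at a fixed amplitude $A$. Conjugating a word by a translation only shifts its phases, and so gives another word. We use this symmetry to build inverses. The idea of refocusing by a finite symmetry group comes from quantum control (Sardharwalla, Cubitt, Harrow and Linden, 2016).

**Lemma 9.** *If $A$ is sufficiently small, the family $P_{\theta,\zeta}^{-1}$ is approximable.*

*Proof.* Let $\|\cdot\|_\sigma$ be the supremum norm on the complex strip of width $\sigma$ about $\mathbb T^2$. Suppose $w=\mathrm{id}+u$ is a word with $\|u\|_\sigma\le\epsilon$, where $\sigma\ge\frac12$ and $\epsilon$ is small. Mean displacement is additive under composition of area-preserving maps, so $\int u\,d\mu=0$.

Put $\delta=\epsilon^{1/20}$ and $m=\lceil\epsilon^{-1/10}\rceil$. Let $w'$ be the product of the $m^2$ words
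$$\mathrm{id}+u(\cdot+c),\qquad c\in m^{-1}\mathbb Z^2/\mathbb Z^2,$$
with $w$ itself acting first. Since $m^2\epsilon\ll\delta$, Cauchy's estimate gives
$$\Big\|w'-\mathrm{id}-\sum_cu(\cdot+c)\Big\|_{\sigma-\delta}\le Cm^4\epsilon^2/\delta .$$
The sum contains only Fourier modes in $m\mathbb Z^2\setminus\{0\}$, so its norm on the smaller strip is at most $Cm^2\epsilon\,e^{-m\delta}$. Hence
$$\|w'-\mathrm{id}\|_{\sigma-\delta}\le\epsilon^{3/2}.$$

Start from $w=P_{0,0}$ and $\sigma=1$, for which $\epsilon=O(A)$, and iterate. For small $A$ the total loss of width is below $\frac12$. We obtain words converging to the identity in $C^2$, each of the form $w_k\circ P_{0,0}$ with $w_k$ a word. So $w_k\to P_{0,0}^{-1}$. Conjugating by translations gives the whole family. ∎

*Proof of Theorem 2.* By Lemma 9, the families
$$P_{\theta+t,0}\circ P_{\theta-t,0}^{-1}=G_{2A\sin t\,\cos(2\pi x+\theta)},\qquad P_{0,\theta-t}^{-1}\circ P_{0,\theta+t}=F_{2A\sin t\,\cos(2\pi y+\theta)}$$
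are approximable. Taking powers gives all amplitudes, so Lemma 8 applies with $\mathcal K=\{1\}$.

Let $w_0$ be the word defined by the prescribed initial phases; it is Hamiltonian. Approximate the family $f_\lambda\circ w_0^{-1}$, with $f_\lambda$ from Lemma 2, by a continuous family of words $w_\lambda$. If the approximation is close enough, Lemma 2 shows that some $w_\lambda\circ w_0$ is weakly hyperbolic. Theorem 3 completes the proof. ∎

## 6 A single pair of shears

We now prove Theorem 1, in four steps.

### 6.1 A controlled flow

Let $T>0$, and let $v(\tau,X)$ be smooth, periodic in both variables, and zero for $\tau$ near the integers. Write $\Phi_{T,v}$ for the time-one map of
$$\frac{dX}{d\tau}=T\psi(y),\qquad \frac{dy}{d\tau}=v(\tau,X).\tag{5}$$
These maps form a class $\mathcal S$ closed under composition: run two of them in succession, for fractions of time proportional to their values of $T$.

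Taking $v=0$ gives $F_{T\psi}$. Letting $T\to0$ shows that every vertical shear is approximable, and this includes vertical translations. Hence the shears $F_{T\psi(\cdot+c)}$ are approximable. So are horizontal shears whose profiles are positive combinations of translates of $\psi$.

Since $\psi$ has mean zero, the positive combination
$$\int_0^1\psi(y+c)\,\big(a_0+a\cos(2\pi kc+\theta)\big)\,dc,\qquad a_0>|a|,$$
is a sinusoid of frequency $k$. Its amplitude and phase are arbitrary whenever $\hat\psi(k)\neq0$. These frequencies have greatest common divisor one, because $\psi$ has least period one.

Lemma 8 therefore applies. It gives a continuous family $(T_\lambda,v_\lambda)$ such that $\Phi_{T_\lambda,v_\lambda}$ is within $\eta/2$ of $f_\lambda$, with $f_\lambda$ and $\eta$ as in Lemma 2. All the $v_\lambda$ vanish on a common interval $|\tau|\le\tau_0$.

### 6.2 The clock

Suppress $\lambda$ from the notation. For large $N$ put
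$$\varepsilon=T/N^2,\qquad \varphi(x)=v(x,Nx)/N,\qquad H=G_\varphi\circ F_{1/N+\varepsilon\psi}.$$
In the coordinate $X=Nx$, the map $H$ lifts to the cylinder $\mathbb R\times\mathbb T$ as
$$\hat H:\qquad X'=X+1+\frac TN\psi(y),\qquad y'=y+\frac1N\,v\Big(\frac{X'}N,X'\Big).$$
It commutes with the translation $\mathsf S(X,y)=(X+N,y)$, and the original torus is the quotient of the cylinder by $\mathsf S$.

Along an orbit write $X_i=i+\xi_i$. Then
$$\xi_{i+1}=\xi_i+\frac TN\psi(y_i),\qquad y_{i+1}=y_i+\frac1N\,v\Big(\frac{i+1+\xi_{i+1}}N,\ \xi_{i+1}\Big).$$
This is a consistent one-step scheme for (5), with step $1/N$. Hence $\mathsf S^{-1}\hat H^N$ converges to the lift of $\Phi_{T,v}$ as $N\to\infty$. The convergence is in $C^2$ on compact sets, uniformly in $\lambda$.

To turn this into a map of a torus we pass to the space of orbits, as in the total renormalisation of Berger, Gourmelon and Helfter (2022). On the strip $|X|\le\tau_0N/2$ the vertical shear vanishes. Let $\Psi$ be a periodic primitive of $\psi$, and put
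$$\Gamma(X,y)=\Big(\frac{X}{1+T\psi(y)/N},\ y+\frac TN\Psi(y)\Big).$$
This map preserves area and tends to the identity on compact sets. On the strip, it conjugates $\hat H$ to the unit translation in $X$.

The map $\hat H$ increases $X$ by between $\frac12$ and $\frac32$, so every orbit crosses the strip exactly once. Define $\pi(z)\in\mathbb T^2$ to be $\Gamma(\hat H^iz)$ modulo one, for any $i$ such that $\hat H^iz$ lies in the strip. Then $\pi$ is an area-preserving local diffeomorphism whose fibres are the orbits of $\hat H$.

The translation $\mathsf S^{-1}$ permutes these orbits. It therefore induces an area-preserving diffeomorphism $R$ of $\mathbb T^2$ with
$$R\circ\pi=\pi\circ\mathsf S^{-1}.$$
On a bounded fundamental domain, $R$ is given by $\Gamma\,\mathsf S^{-1}\hat H^N\Gamma^{-1}$. So $R\to\Phi_{T,v}$ in $C^2$, uniformly in $\lambda$, and $R$ depends continuously on $\lambda$.

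By Lemma 2, for every large $N$ there is a value of $\lambda$ for which $R$ is weakly hyperbolic. Fix such $N$ and $\lambda$, and let $Z,Q$ be the data of $R$. From now on constants may depend on $N$.

### 6.3 Returning to the original map

We claim that a power of $H$ is weakly hyperbolic.

For $p\in Z$, the fibre $\pi^{-1}(p)$ is a single orbit of $\hat H$. It is invariant under $\mathsf S$, because $R(p)=p$. It therefore projects to a periodic orbit of $H$. The derivative around this orbit is conjugate to $DR(p)=I$.

Let $\tilde Z$ be the union of these periodic orbits, and let $q\ge4N+4$ be a common multiple of their periods. Then $H^q$ satisfies (W1) on $\tilde Z$.

Choose a smooth non-decreasing function $W(X)$, equal to $0$ for $X\le2$ and to $1$ for $X\ge N-2$. On $0\le X\le N$ define
$$\tilde Q=(1-W)\,\pi^*Q+W\,\pi^*R^*Q .$$
Since $\pi^*R^*Q=(\mathsf S^{-1})^*\pi^*Q$, the two ends match. So $\tilde Q$ is a smooth form on the original torus minus $\tilde Z$.

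The form $\tilde Q$ lies between $\pi^*Q$ and $\pi^*R^*Q$. Its larger eigenvalue is therefore bounded below by a positive constant, and its smaller eigenvalue is bounded above by a negative one. The other bounds in (W2) are inherited from $Q$.

Because $\pi\circ\hat H=\pi$, on $0\le X<N$ we have
$$H^*\tilde Q-\tilde Q=(W\circ\hat H-W)\,\pi^*(R^*Q-Q)\ge0 .$$
In $q$ steps every orbit completes a full circuit from $X=0$ to $X=N$. During this circuit the increments of $W$ add up to one, so $\tilde Q$ gains a full copy of $\pi^*(R^*Q-Q)$. A bounded number of iterates of $H$ changes lengths, and the distance to $\tilde Z$, by bounded factors. Thus (W3) for $R$ implies (W3) for $H^q$, proving the claim.

### 6.4 Trigonometric polynomials

Consider any pair of smooth profiles which is $C^2$-close to the present pair, and agrees with it to first order at the coordinates of the points of $\tilde Z$. The new map has the same orbits through $\tilde Z$, with the same derivatives along them. Its $q$-th power is therefore weakly hyperbolic by Lemma 1, and the map has property (P) by Theorem 3.

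It remains to choose the vertical profile to be a trigonometric polynomial. Take a long partial sum of the Fourier series of $\varphi$. Its values and first derivatives at the finitely many required points have small errors. Correct these by Hermite interpolation with a trigonometric polynomial of fixed degree. The result is as $C^2$-close to $\varphi$ as we wish.

The $q$-th power of the resulting map is weakly hyperbolic, so the argument just given also proves the persistence statement for it. The bounds $\varepsilon=O(N^{-2})$ and $\varphi=O(N^{-1})$ hold because the family $(T_\lambda,v_\lambda)$ is compact. This proves Theorem 1. ∎

*Proof of Corollary 1.* The velocity fields are time-periodic and uniformly Lipschitz in space. For every $p<2$, property (P) therefore implies that mean-zero inviscid solutions satisfy
$$\|g(t)\|_{H^{-1}}\le C(t-t_0)^{-p}\|g(t_0)\|_{H^1}\qquad(t>t_0),$$
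uniformly in $t_0$. Under this hypothesis, Theorem 2.1 of Coti Zelati, Delgadino and Elgindi (2020) gives decay of the viscous solutions in $L^2$ on the time scale $\kappa^{-2/(2+p)}$. Let $p\to2$. ∎

## 7 Discussion

### 7.1 Comparison with tent-shaped shears

For tent profiles, one constant cone field works throughout an open set of parameters. The cone fields used here rotate from point to point and are singular on finitely many periodic orbits. The price of smoothness is that these orbits must be kept neutral. Accordingly, the mixing maps in Theorem 1 fill an open subset of an affine space of profiles of finite codimension.

The neutral orbits also fix the rate. A disc of radius about $1/n$ around one of them survives for $n$ periods, and this is the source of the lower bound in property (P). An exponentially mixing pair of smooth shears would have to avoid such orbits, and so would need a different mechanism.

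### 7.2 The size of the parameters

We have no useful bounds on $N$, on the degree of $\varphi$, or on the period in Theorem 2. In particular, the results do not decide whether two pure sine shears can be mixing.

The restriction $A<A_0$ is used only in Lemma 9. If two consecutive shears are allowed to have the same direction, then shifting a phase by $\pi$ gives an exact inverse, and the proof of Theorem 2 works at every amplitude. With strict alternation, the case of large amplitude remains open.

## References

Barreira, L. and Pesin, Ya. (2007). *Nonuniform Hyperbolicity*. Cambridge University Press.

Berger, P., Gourmelon, N. and Helfter, M. (2022). Every diffeomorphism is a total renormalization of a close to identity map. arXiv:2210.09064.

Berger, P. and Turaev, D. (2022). Generators of groups of Hamiltonian maps. arXiv:2210.14710.

Blumenthal, A., Coti Zelati, M. and Gvalani, R. S. (2023). Exponential mixing for random dynamical systems and an example of Pierrehumbert. *Annals of Probability*, 51.

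Cooperman, W. (2023). Exponential mixing by shear flows. *SIAM Journal on Mathematical Analysis*, 55.

Coti Zelati, M., Delgadino, M. G. and Elgindi, T. M. (2020). On the relation between enhanced dissipation timescales and mixing rates. *Communications on Pure and Applied Mathematics*, 73.

Dolgopyat, D., Fayad, B. and Okunev, A. (2026). Long-time stochasticity for periodic iterations of random surface maps. arXiv:2610.42083.

Duarte, P. (1994). Plenty of elliptic islands for the standard family of area preserving maps. *Annales de l'Institut Henri Poincaré C*, 11.

Elgindi, T. M., Liss, K. and Mattingly, J. C. (2023). Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$. arXiv:2304.05374.

Gerber, M. (1985). Conditional stability and real analytic pseudo-Anosov maps. *Memoirs of the American Mathematical Society*, 54(321).

Gerber, M. and Katok, A. (1982). Smooth models of Thurston's pseudo-Anosov maps. *Annales scientifiques de l'École Normale Supérieure*, 15.

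Jiang, N. and Zhang, W. (2026). A smooth autonomous flow with exponential mixing on the three-torus. arXiv:2610.15717.

Katok, A. (1979). Bernoulli diffeomorphisms on surfaces. *Annals of Mathematics*, 110.

Lewowicz, J. (1980). Lyapunov functions and topological stability. *Journal of Differential Equations*, 38.

Lewowicz, J. and Lima de Sá, E. (1991). Analytic models of pseudo-Anosov maps. *Ergodic Theory and Dynamical Systems*.

Liverani, C. and Martens, M. (2005). Convergence to equilibrium for intermittent symplectic maps. *Communications in Mathematical Physics*, 260.

Myers Hill, J., Sturman, R. and Wilson, M. C. T. (2021). Exponential mixing by orthogonal non-monotonic shears. arXiv:2112.05463.

OpenAI (2026). Positive metric entropy for the standard map at large parameters. Preprint, github.com/openai/math.

Pesin, Ya. (1977). Characteristic Lyapunov exponents and smooth ergodic theory. *Russian Mathematical Surveys*, 32(4).

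Pesin, Ya., Senti, S. and Shahidi, F. (2020). Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous. arXiv:2003.08503.

Pierrehumbert, R. T. (1994). Tracer microstructure in the large-eddy dominated regime. *Chaos, Solitons & Fractals*, 4.

Sardharwalla, I. S. B., Cubitt, T. S., Harrow, A. W. and Linden, N. (2016). Universal refocusing of systematic quantum noise. arXiv:1602.07963.

Slijepčević, S. (2026). Positivity of metric entropy of the standard map at large parameters. arXiv:2611.09361.

Veconi, D. (2025). Polynomial decay of correlations of pseudo-Anosov diffeomorphisms. arXiv:2504.08162.
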